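\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\a{\mathbf{a}}
\def\v{\mathbf{v}}
\def\w{\mathbf{w}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\J{\mathcal{J}}
\def\O{\mathcal{O}}
\def\W{\mathcal{W}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Murphy's law for components of Springer fibers]
{Murphy's Law for the Irreducible Components of Springer Fibers and
Quiver Varieties}
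\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The irreducible components of Springer fibers and of Lagrangian quiver
varieties of type $A$ are labelled by Young tableaux. We show that
their geometry is universal. Already for nilpotent matrices with
$u^3=0$, every projective scheme is a fiber of a small modification of
an open subset of a component, and every singularity defined over $\Q$
occurs on an intersection of components. In particular, components
need not be normal or Cohen--Macaulay, whereas they always are when
$u^2=0$. We also show that every simple Hodge structure arising from a
variety over $\Q$ occurs, up to a Tate twist, in the cohomology of a
component. Thus components need not have affine pavings.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Sp76}, Spaltenstein labelled the irreducible components of
the Springer fibers of type $A$ by standard Young tableaux. These
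fibers are special cases of Nakajima's Lagrangian quiver varieties
\cite{N94,Ma05}, whose components form a crystal \cite{KS97,Sai02}. In
\cite{Sav06}, building on \cite{FS03}, Savage identified this crystal
with the crystals of tableaux and Young walls in finite and affine
types $A$ and $D$. In these descriptions the combinatorial label
prescribes a dense subset of the component, and the component itself
is obtained by taking a closure. Recent work on the components in type
$A$, such as \cite{LM,La26}, is likewise concerned with their generic
points. The present paper asks what the closures look like.

For special Jordan types the answer is well behaved. All components of
the Springer fiber of a nilpotent matrix $u$ are smooth if $u$ is of
hook or two-row type \cite{Fu03}. Singular components were found by
Vargas \cite{Va79}, and Fresse and Melnikov determined the Jordan
types for which they exist \cite{FM10}. Perrin and Smirnov proved that
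when $u^2=0$ every component is normal, Cohen--Macaulay and has
rational singularities \cite{PS12}. Moreover, the whole Springer fiber
is always paved by affine spaces \cite{Sp76}. Schubert varieties have
all of these properties, and one is led to ask which of them hold for
an arbitrary component in type $A$. We are not aware of an earlier
answer. We prove that all of them fail, and that they do so because
the components obey forms of Murphy's law in the sense of Vakil
\cite{Vak06}.

We have three main results. The first, Theorem~\ref{thm:local},
concerns a single component for a matrix whose Jordan blocks all have
size three. Given any projective scheme $Y$ and any integer $c$, we
find such a component and a modification of an open subset of it which
has $Y$ as a fiber, is an isomorphism outside codimension $c$, and has
a normal local complete intersection as its source. Consequently, a
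component can have any number of branches at a point, its
normalization can fail to be Cohen--Macaulay, and its local
intersection cohomology can agree with the cohomology of any
projective variety in any prescribed range of degrees. By \cite{PS12},
block size three is the smallest possible. The same singularities
occur on orbital varieties and Mirkovi\'c--Vilonen cycles, and on
quiver varieties of the fixed type $A_{17}$. The second result,
Theorem~\ref{thm:inter}, says that for the same Jordan types every
singularity of finite type over $\Q$ occurs on an intersection of
components. The third, Theorem~\ref{thm:global}, is global. Up to Tate
twists, the cohomology groups of the components contain, as
composition factors, all the simple Hodge structures which come from
varieties over $\Q$. We also exhibit a component for $GL_{36}$ with
non-zero cohomology in odd degree. So although tableaux index the
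components very simply, the varieties they index are about as
complicated as varieties can be.

All three results come from one construction. For a rectangular Jordan
type, we show that the conormal variety of the locus where a Schubert
problem has a solution is an open subset of a component, and that the
locus itself is a connected component of the fixed set of a torus
(Theorem~\ref{thm:comp}). Several ideas are borrowed. We describe
lattices by matrix polynomials as in \cite{Lu81,MVy22}. That every
projective variety is a quiver Grassmannian is due to Reineke
\cite{Re13}; our encoding adapts those of Hille \cite{Hi15} and Ringel
\cite{Ri18}. The vector bundles of Section~\ref{sec:mod} generalize
the one which collapses onto the Kashiwara--Saito singularity
\cite{KS97}. The use of point configurations in the plane goes back to
Mn\"ev \cite{Mn88}, and, for motives, to Belkale and Brosnan
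\cite{BB03}.

The paper is arranged as follows. Section~\ref{sec:review} recalls
Springer fibers and their relation to quiver varieties. In
Section~\ref{sec:schubert} we attach components to Schubert problems,
and in Section~\ref{sec:qg} we express quiver Grassmannians as
Schubert problems for three flags. Section~\ref{sec:mod} constructs
the modification. The three main theorems are proved in
Sections~\ref{sec:sing}, \ref{sec:inter} and \ref{sec:cohom}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Springer fibers and quiver varieties}
\label{sec:review}

We work over $\C$. Varieties and their irreducible components carry
the reduced structure, and cohomology has rational coefficients.
\emph{Smooth equivalence} is the equivalence relation on pointed
schemes generated by smooth morphisms. If $D$ is a closed irreducible
subvariety of a smooth variety $M$, then $\Con(D)\subset T^*M$ is the
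closure of the conormal bundle to the smooth locus of $D$. It is
irreducible of dimension $\dim M$.

\subsection{Springer fibers}

Let $u$ be a nilpotent endomorphism of $\C^N$ and let
$\a=(a_1,\dots,a_\ell)$ be a composition of $N$. The
\emph{Spaltenstein variety} $\B_u^\a$ consists of the flags
\[
\C^N=M^0\supset M^1\supset\dots\supset M^\ell=0,\qquad
\dim M^{i-1}/M^i=a_i,\qquad uM^{i-1}\subset M^i .
\]
For $\a=(1,\dots,1)$ this is the \emph{Springer fiber} $\B_u$. By
\cite{Sp76}, $\B_u$ has pure dimension $\sum_i\binom{\mu_i}{2}$, where
$\mu_i=\dim(\ker u^i/\ker u^{i-1})$.

Every complete flag which refines a point of $\B_u^\a$ lies in $\B_u$.
For a closed subvariety $X\subset\B_u^\a$, let $\hat X\subset\B_u$ be
the variety of complete flags refining a point of $X$. Then
$\hat X\to X$ is a Zariski locally trivial bundle whose fiber is a
product of flag varieties, of dimension $\sum_i\binom{a_i}{2}$.
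Comparing dimensions gives the following.

\begin{lem}
\label{lem:dim}
If $X\subset\B_u^\a$ is closed and irreducible of dimension
$\dim\B_u-\sum_i\binom{a_i}{2}$, then $X$ is an irreducible component
of $\B_u^\a$ and $\hat X$ is an irreducible component of $\B_u$.
\end{lem}

\subsection{Quiver varieties}

Let $\mathcal{L}(\v,\w)$ denote Nakajima's Lagrangian quiver variety,
in the notation of \cite[\S2]{Sav06}. In type $A$, the components of
$\bigsqcup_\v\mathcal{L}(\v,\w)$ correspond to the semistandard
tableaux whose shape is given by the highest weight $\w$
\cite[\S5]{Sav06}. We will not need the definition, only the following
theorem of Maffei.

\begin{prop}[\cite{Ma05}]
\label{prop:maffei}
Suppose that $u^{\ell-1}=0$ and $\B_u^\a\ne\emptyset$. Let $\w_i$ be
the number of Jordan blocks of $u$ of size $i$. Then $\B_u^\a$ is
isomorphic to the variety $\mathcal{L}(\v,\w)$ of type $A_{\ell-1}$
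for a suitable $\v$.
\end{prop}

\subsection{Orbital varieties and Mirkovi\'c--Vilonen cycles}

Let $\mathfrak{n}$ be the space of strictly upper triangular matrices
and $\O_u$ the conjugacy class of $u$. The components of
$\O_u\cap\mathfrak{n}$ are called \emph{orbital varieties}. The next
lemma is well known.

\begin{lem}
\label{lem:transfer}
Each point of a component of $\B_u$ is smoothly equivalent to a point
of an orbital variety, and to a point of a Mirkovi\'c--Vilonen cycle
for $GL_N$.
\end{lem}

\begin{proof}
The variety $\{g\in GL_N \mid g^{-1}ug\in\mathfrak{n}\}$ is a
principal bundle over $\B_u$ for the Borel subgroup, and over
$\O_u\cap\mathfrak{n}$ for the centralizer of $u$. Both groups are
connected, and the first claim follows. The map
$v\mapsto(1+t^{-1}v)\C[[t]]^N$ is an equivariant open embedding of the
nilpotent cone into a spherical Schubert variety of the affine
Grassmannian, and it takes $\O_u$ onto an open subset of a spherical
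orbit \cite{Lu81}. The semi-infinite orbit of the base point is the
attracting set of that point for a regular dominant cocharacter, so
its preimage is $\mathfrak{n}$. Hence orbital varieties are open
subsets of Mirkovi\'c--Vilonen cycles.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Components attached to Schubert problems}
\label{sec:schubert}

Let $C$ be a vector space of dimension $r$ and let $n\ge1$. From now
on, $u$ is multiplication by $t$ on $C[t]/t^nC[t]$. It has $r$ Jordan
blocks of size $n$, and we say that it has type $(n^r)$. Fix partial
flag varieties $\F_1,\dots,\F_n$ of $C$, and put
$\F=\F_1\times\dots\times\F_n$. We write a point of $\F_j$ as a
decreasing flag $F_j=(F_j^a)_a$. The trace form identifies the
cotangent space at $F_j$ with the space of $\xi_j\in\End C$ such that
$\xi_jF_j^a\subset F_j^{a+1}$ for all $a$. Let $\a$ be the composition
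of $nr$ obtained by concatenating the types of $\F_1,\dots,\F_n$. Since
$\dim\B_u=n\binom r2$, we have
\begin{equation}
\label{eq:dim}
\dim\F=\dim\B_u-\sum_i\binom{a_i}{2}.
\end{equation}
The group $GL(C)$ acts on $\B_u^\a$, and so does $\C^*$, by rescaling
$t$. These actions commute.

\begin{prop}
\label{prop:chart}
There is a $GL(C)\times\C^*$-stable open subset
$\mathcal{U}\subset\B_u^\a$ and an equivariant isomorphism
\[
\mathcal{U}\cong\{(F,\xi)\in T^*\F \mid
(t-\xi_1)(t-\xi_2)\cdots(t-\xi_n)=t^n\},
\]
where $z\in\C^*$ acts on the right hand side by $\xi\mapsto z^{-1}\xi$.
\end{prop}

\begin{proof}
We regard the terms of a flag in $\B_u^\a$ as $\C[t]$-submodules of
$C[t]$ containing $t^nC[t]$. Let $M_j$ be the term of codimension
$jr$. Define $\mathcal{U}$ by the condition that, for each $j$, $M_j$
is complementary to the space of polynomials of degree less than $j$.

On $\mathcal{U}$ there is a unique monic $p_j\in(\End C)[t]$ of degree
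$j$ with $p_jC\subset M_j$. The submodule $p_jC[t]$ has codimension
$jr$, so it equals $M_j$. In particular $p_0=1$ and $p_n=t^n$. The
inclusion $M_j\subset M_{j-1}$ means that $p_j=p_{j-1}(t-\xi_j)$ for
some $\xi_j\in\End C$. Multiplication by $p_{j-1}$ gives
\[
C\cong C[t]/(t-\xi_j)C[t]\cong M_{j-1}/M_j,
\]
and $t$ acts on $C$ by $\xi_j$. Thus the terms between $M_{j-1}$ and
$M_j$ amount to a flag $F_j\in\F_j$ with
$\xi_jF_j^a\subset F_j^{a+1}$. The inverse map sends $(F,\xi)$ to the
flag with terms $p_{j-1}\bigl(F_j^a+(t-\xi_j)C[t]\bigr)$. Both maps are
regular, and the last formula shows that they are equivariant.
\end{proof}

We identify $\mathcal{U}$ with its image in $T^*\F$. It contains the
zero section $\F$.

\begin{defin}
Fix $d$, and for each $j$ let $\Omega_j$ be the closure of a
$GL(C)$-orbit in $\Gr(d,C)\times\F_j$. The corresponding
\emph{Schubert locus} is
\[
D=\{F\in\F \mid \text{there is $V\in\Gr(d,C)$ with
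$(V,F_j)\in\Omega_j$ for all $j$}\}.
\]
\end{defin}

Recall that $\Omega_j$ is given by inequalities
$\dim(V\cap F_j^a)\ge e_j^a$, where the $e_j^a$ are the values of the
left hand sides on the orbit. The fiber of $\Omega_j$ over a given $V$
is a Schubert variety. So $D$ is the image of an irreducible projective
variety, and is therefore closed and irreducible. Note that $\F$ itself
is a Schubert locus.

\begin{theo}
\label{thm:comp}
Let $D\subset\F$ be a Schubert locus. Then
$\Con(D)\subset\mathcal{U}$. Let $X_D$ be the closure of $\Con(D)$ in
$\B_u^\a$.
\begin{enumerate}
\item $X_D$ is an irreducible component of $\B_u^\a$, and $\hat X_D$
is an irreducible component of $\B_u$.
\item $X_D\cap\mathcal{U}=\Con(D)$ and $X_\F=\F$.
\item The scheme-theoretic intersection $X_D\cap X_\F$ is the reduced
variety $D$.
\item $D$ is a connected component of the fixed set $X_D^{\C^*}$.
\end{enumerate}
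\end{theo}

\begin{proof}
Let $F$ be a smooth point of $D$, let $\xi$ be conormal to $D$ at $F$,
and choose $V$ with $(V,F_j)\in\Omega_j$ for all $j$. Since $D$ is
stable under the diagonal action of $GL(C)$, we have $\sum_j\xi_j=0$.
We also remain in $D$ if we move a single flag $F_j$ by the stabilizer
of $V$. Hence $\tr(\xi_jb)=0$ for every $b\in\End C$ preserving $V$.
This says that $\xi_jC\subset V$ and $\xi_jV=0$. So $\xi_i\xi_j=0$ for
all $i,j$, and
\[
(t-\xi_1)\cdots(t-\xi_n)=t^n-(\xi_1+\dots+\xi_n)t^{n-1}=t^n .
\]
As $\mathcal{U}$ is closed in $T^*\F$, it contains $\Con(D)$ as a
closed subset. This and the completeness of $\F$ give (2). Part (1)
follows from \eqref{eq:dim} and Lemma~\ref{lem:dim}.

The ideal of $\Con(D)$ is homogeneous in $\xi$. Setting $\xi=0$ in it
therefore gives its part of degree zero. That part consists of the
functions on $\F$ which vanish on $\Con(D)$, so it is the ideal of
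$D$. This proves (3). Finally, $D=X_D^{\C^*}\cap\mathcal{U}$ is open in
$X_D^{\C^*}$, and it is also projective and connected.
\end{proof}

For example, let $n=3$, $r=2$ and $\F=(\P^1)^3$. The Schubert loci are
$\F$, the three large diagonals and the small diagonal. They account
for all five components of the Springer fiber of type $(3^2)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Quiver Grassmannians and triples of flags}
\label{sec:qg}

Consider graded vector spaces $A=\bigoplus_{k=1}^KA_k$ and
$B=\bigoplus_{l=1}^LB_l$ with non-zero summands, and let
$R=\Hom(B,A)$. A point $x\in R$ is a representation of the complete
bipartite quiver with $L$ sources and $K$ sinks. Let $P$ be the variety
of pairs of graded subspaces $A'=\bigoplus_kA'_k\subset A$ and
$B'=\bigoplus_lB'_l\subset B$ whose summands have prescribed
dimensions. It is a product of Grassmannians. The \emph{quiver
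Grassmannian} $P_x\subset P$ is the closed subscheme defined by
$xB'\subset A'$. We set
\[
\D=\{x\in R \mid P_x\ne\emptyset\}.
\]
This is the image of a vector bundle over $P$ under a projective
morphism, so it is closed and irreducible.

\begin{prop}
\label{prop:three}
Let $C=A\oplus B$ and $n=3$. There is a choice of $\F$, for which $\a$
has $2(K+L)+2$ parts, a smooth irreducible variety $O$, and an open
embedding $O\times R\to\F$ with the following property. For every
choice of the dimensions defining $P$, there is a Schubert locus
$D\subset\F$ whose preimage is $O\times\D$. In particular,
$O\times\Con(\D)$ is an open subset of $X_D$.
\end{prop}

\begin{proof}
List the spaces $A_k$ and $B_l$ as $C_1,\dots,C_{K+L}$. Let $F_1$ be
the flag with terms $C_{>a}=\bigoplus_{i>a}C_i$, and $F_2$ the flag
with terms $C_{\le a}=\bigoplus_{i\le a}C_i$. Let $\F_1,\F_2$ be the
corresponding flag varieties and let $\F_3=\Gr(\dim B,C)$. The orbit
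of $(F_1,F_2)$ is open in $\F_1\times\F_2$, and $GL(C)$ is Zariski
locally trivial over it. Choose a non-empty open subset $O$ of this
orbit and a section $s:O\to GL(C)$. If $\Gamma_x\subset C$ denotes the
graph of $x$, then $(o,x)\mapsto s(o)\cdot(F_1,F_2,\Gamma_x)$ is an
open embedding.

Let $d_i$ be the dimension prescribed for the subspace of $C_i$, and
put $d=\sum_id_i$. Define $D$ by the Schubert conditions which, at the
point $(F_1,F_2,\Gamma_x)$, read
\[
\dim(V\cap C_{>a})\ge\sum_{i>a}d_i,\qquad
\dim(V\cap C_{\le a})\ge\sum_{i\le a}d_i,\qquad
\dim(V\cap\Gamma_x)\ge\dim B'.
\]
The first two families of inequalities hold if and only if
$V=(V\cap C_{\le a})\oplus(V\cap C_{>a})$ for all $a$, with summands of
the stated dimensions. This means that $V=A'\oplus B'$ with
$(A',B')\in P$. In that case
$V\cap\Gamma_x\cong\{b\in B'\mid xb\in A'\}$, and so the last
inequality says that $xB'\subset A'$. Since $D$ is $GL(C)$-stable, its
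preimage is $O\times\D$. The final claim follows from
Theorem~\ref{thm:comp}(2).
\end{proof}

The next proposition is a form of the theorem of Reineke and Ringel
\cite{Re13,Ri18}. We include a proof because we need the scheme
structure.

\begin{prop}
\label{prop:encode}
Every non-empty projective scheme $Y$ is isomorphic to some $P_x$ with
$K=4$ and $L=2$.
\end{prop}

\begin{proof}
After a Veronese embedding, $Y$ is cut out scheme-theoretically by
quadrics in the space $\P(E)$ of lines in a vector space $E$. Let
$h=\dim E$, and let $W\subset E\otimes E$ be the space of symmetric
tensors annihilated by these quadrics. Let
$\iota:W\otimes E^*\to E$ be contraction in the second factor. Choose
$S_1,S_2\in\End E^*$ which generate this algebra, for instance a
nilpotent Jordan block and its transpose. Put
\[
B_1=B_2=A_1=A_2=A_3=W\otimes E^*,\qquad A_4=E,\qquad
x=\begin{pmatrix}
1&1\\ 1&1\otimes S_1\\ 1&1\otimes S_2\\ \iota&0
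\end{pmatrix}.
\]
We prescribe dimension $h$ for the subspaces of the five copies of
$W\otimes E^*$, and dimension $1$ for $A_4'$.

Consider a point of $P_x$ with values in a commutative $\C$-algebra,
and extend scalars to that algebra. The identity blocks give
inclusions between direct summands of equal rank, so
$B'_1=B'_2=A'_1=A'_2=A'_3$. This common submodule is stable under
$S_1$ and $S_2$, hence under $\End E^*$. It is therefore of the form
$\lambda\otimes E^*$, where $\lambda\subset W$ is a summand of rank
one. The block $\iota$ gives the remaining condition,
$\lambda\subset A_4'\otimes E$. As $\lambda$ consists of symmetric
tensors, this is equivalent to $\lambda\subset A_4'\otimes A_4'$, and
so, by rank, to $\lambda=A_4'\otimes A_4'$. Thus the points of $P_x$
are the rank one summands $A_4'\subset E$ with
$A_4'\otimes A_4'\subset W$. These are the points of $Y$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

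\section{A modification of the conormal variety}
\label{sec:mod}

\begin{defin}
Let $X$ be an irreducible variety and $c\ge2$. A
\emph{$c$-modification} of $X$ is a projective morphism
$\pi:\tilde X\to X$ such that
\begin{enumerate}
\item $\tilde X$ is an irreducible, normal, local complete
intersection, and
\item $\pi$ is an isomorphism over a smooth open subset
$X^\circ\subset X$, and the complement of $\pi^{-1}(X^\circ)$ has
codimension at least $c$ in $\tilde X$.
\end{enumerate}
\end{defin}

Start with data $A_k$ ($1\le k\le K$), $B_l$ ($1\le l\le L$) and $P$ as
in Section~\ref{sec:qg}. Let $\delta=\dim P$, let $e$ be the largest of
the dimensions of the $A_k$ and $B_l$, and let $c\ge2$. We \emph{pad}
the data by adding two summands $A_0$ and $B_0$, each of dimension
\[
m=c+\delta+e,
\]
and prescribing $A_0'=0$ and $B_0'=B_0$. This does not change $P$. If
a representation $x$ is extended by zero, then $P_x$ does not change
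either. For the rest of this section, $A$, $B$, $R$ and $\D$ refer to
the padded data. We identify $R^*$ with $\Hom(A,B)$ by the trace, so
that $\Con(\D)\subset R\times R^*$.

\begin{prop}
\label{prop:mod}
There is a $c$-modification $\pi:\tilde Z\to\Con(\D)$ whose
scheme-theoretic fiber over $(x,0)$ is $P_x$, for every $x\in\D$.
\end{prop}

\begin{proof}
Let $\W\subset P\times R\times R^*$ be the vector bundle over $P$
defined by
\[
xB'\subset A',\qquad yA'=0,\qquad yA\subset B' \qquad (x\in R,\ y\in R^*).
\]
The spaces of such $x$ and of such $y$ are annihilators of each other.
Hence $\dim\W=\dim R+\delta$. On $\W$, the map $xy$ kills $A'$ and has
image in $A'$, while $yx$ kills $B'$ and has image in $B'$. Their
diagonal blocks
\[
(xy)_{kk}\in\Hom(A_k/A_k',A_k'),\qquad
(yx)_{ll}\in\Hom(B_l/B_l',B_l')
\]
therefore form a section $\sigma$ of a vector bundle of rank $\delta$
on $\W$. The blocks with $k=0$ or $l=0$ lie in zero spaces. Let
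$\tilde Z$ be the zero scheme of $\sigma$, and let
$\pi:\tilde Z\to R\times R^*$ be the projection. It is projective.
Since $\sigma$ vanishes identically when $y=0$, the fiber over $(x,0)$
is the scheme $P_x$.

Let $\W^\circ\subset\W$ be the open subset on which
\begin{equation}
\label{eq:open}
y:A_k/A_k'\to B' \text{ is injective},\qquad
\pr_l\circ\, y:A/A'\to B_l' \text{ is surjective}
\end{equation}
for all $k,l\ge1$. Put $\tilde Z^\circ=\tilde Z\cap\W^\circ$. Fix $A'$,
$B'$ and $y$ satisfying \eqref{eq:open}. We claim that the linear map
$x\mapsto\sigma$ is surjective. Choose graded complements $A''$ and
$B''$ of $A'$ and $B'$. If $x\in\Hom(B/B'',A')$, then $yx=0$, and the
blocks $(xy)_{kk}$ take arbitrary values by the first condition in
\eqref{eq:open}. If $x\in\Hom(B/B',A'')$, then $xy=0$, and the blocks
$(yx)_{ll}$ take arbitrary values by the second. This proves the
claim. So $\tilde Z^\circ$ is a vector bundle over the smooth
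irreducible variety of triples $(A',B',y)$ satisfying \eqref{eq:open},
and $\dim\tilde Z^\circ=\dim R$.

Each map in \eqref{eq:open} is an arbitrary matrix with one side of
length at most $e$ and the other of length at least $m$. Hence
$\W\setminus\W^\circ$ has codimension at least $m-e+1$ in $\W$, and
\[
\dim(\tilde Z\setminus\tilde Z^\circ)\le\dim R+\delta-(m-e+1)<\dim R-c .
\]
On the other hand, $\tilde Z$ is locally defined by $\delta$ equations,
so each of its components has dimension at least $\dim R$. It follows
that $\tilde Z$ is irreducible of dimension $\dim R$ and is a local
complete intersection. It is smooth outside codimension $c\ge2$, so it
is reduced and normal by Serre's criterion.

Let $Z=\pi(\tilde Z)$. The conditions \eqref{eq:open} say that the
ranks of $y|_{A_k}$ and $\pr_l\circ\,y$ take their largest possible
values. So $\tilde Z^\circ$ is the preimage of an open subset
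$Z^\circ\subset Z$. Over $Z^\circ$ the map $\pi$ has the regular inverse
given by $A_k'=\ker(y|_{A_k})$ and $B_l'=(\pr_l\circ\,y)(A)$ for
$k,l\ge1$. Thus $\pi$ is a $c$-modification of $Z$.

It remains to show that $Z=\Con(\D)$. Let $y$ be conormal to $\D$ at a
smooth point $x$, and choose $(A',B')\in P_x$. The variety $\D$
contains the linear space $\{x'\mid x'B'\subset A'\}$, which passes
through $x$. Hence $y$ annihilates this space, that is,
$(A',B',x,y)\in\W$. Moreover $\D$ is stable under
$\prod_kGL(A_k)\times\prod_lGL(B_l)$, which gives $(xy)_{kk}=0$ and
$(yx)_{ll}=0$. So $\Con(\D)\subset Z$. Both varieties are closed and
irreducible of dimension $\dim R$, so they are equal.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Singularities of components}
\label{sec:sing}

\begin{theo}
\label{thm:local}
Let $Y$ be a non-empty complex projective scheme and let $c\ge2$. There
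is an integer $r$, an open subset $X$ of an irreducible component of
the Springer fiber of type $(3^r)$, a point $p\in X$, and a
$c$-modification $\pi:\tilde X\to X$ with
\[
\pi^{-1}(p)\cong Y \quad\text{as schemes.}
\]
The same holds for an irreducible component of a quiver variety
$\mathcal{L}(\v,\w)$ of type $A_{17}$ with highest weight
$\w=r\omega_3$.
\end{theo}

\begin{proof}
Write $Y\cong P_x$ using Proposition~\ref{prop:encode}, and pad the
data. There are now $5+3=8$ summands. By Proposition~\ref{prop:three},
$O\times\Con(\D)$ is an open subset of a component $X_D$ of $\B_u^\a$,
where $u$ has type $(3^r)$ and $\a$ has $18$ parts. Take the product of
$O$ with the modification of Proposition~\ref{prop:mod}, and let
$p=(o,(x,0))$ for any $o\in O$. In view of
Proposition~\ref{prop:maffei}, this proves the second statement. A
neighborhood of $p$ lifts to an open subset of $\hat X_D$ which is its
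product with a smooth irreducible variety. This proves the first.
\end{proof}

We now read off the properties of $X$ at $p$. Let $IC_X$ be the
intersection complex, normalized so that it is the constant sheaf in
degree zero on the smooth locus.

\begin{cor}
\label{cor:local}
In the situation of Theorem~\ref{thm:local}, the following hold.
\begin{enumerate}
\item The analytic branches of $X$ at $p$ are in bijection with the
connected components of $Y$. If $Y$ is finite, it is the
scheme-theoretic fiber of the normalization over $p$.
\item If $Y$ is disconnected, then $X$ is neither normal nor
Cohen--Macaulay at $p$.
\item If $d=\dim Y\ge1$, $H^d(Y,\O_Y)\ne0$ and $c\ge d+2$, then the
normalization of $X$ is not Cohen--Macaulay. In particular it does not
have rational singularities.
\item For $i\le c-2$ there is an isomorphism of mixed Hodge structures
\[
\mathcal{H}^i(IC_X)_p\cong H^i(Y,\Q).
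\]
\end{enumerate}
\end{cor}

\begin{proof}
Since $\tilde X$ is normal, $\pi$ factors through the normalization
$X^\nu$. By Zariski's main theorem, the fibers of $\tilde X\to X^\nu$
are connected. So the points of $X^\nu$ over $p$, which are the
branches, correspond to the connected components of $Y$. If $Y$ is
finite, then $\pi$ is finite over a neighborhood of $p$, and there
$\tilde X=X^\nu$. This proves (1). As $X$ is smooth in codimension one,
it is normal wherever it is Cohen--Macaulay. So (2) follows from (1).

Let $j:X^\circ\to X$ be the inclusion. It factors through open
embeddings of $X^\circ$ into $\tilde X$ and into $X^\nu$, and in all
three varieties the complement of $X^\circ$ has codimension at least
$c$. For an open embedding $j'$ with such a complement into a
Cohen--Macaulay variety, $j'_*\O=\O$ and $R^ij'_*\O=0$ for
$0<i\le c-2$. Applying this to $\tilde X$, we obtain
$R^dj_*\O\cong R^d\pi_*\O_{\tilde X}$. If $X^\nu$ were
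Cohen--Macaulay, the same fact and the finiteness of $X^\nu\to X$ would
give $R^dj_*\O=0$. But the fiber $Y$ has dimension $d$, so
$R^{d+1}\pi_*$ of its ideal sheaf vanishes at $p$. Hence the stalk of
$R^d\pi_*\O_{\tilde X}$ at $p$ surjects onto $H^d(Y,\O_Y)\ne0$. This
proves (3).

For (4), let $M$ be an irreducible variety and $\mathcal{K}$ a complex
such that $\mathcal{K}[\dim M]$ is perverse. If $\kappa$ is the
inclusion of a closed subset of codimension at least $c$, then
$\kappa^!\mathcal{K}$ lies in degrees $\ge c$. So, if $j'$ is the
inclusion of the complement, the cone of
$\mathcal{K}\to Rj'_*j'^*\mathcal{K}$ lies in degrees $\ge c-1$. This
applies to $IC_X$. It also applies to the constant sheaf on
$\tilde X$, because $\tilde X$ is a local complete intersection
\cite[Theorem~5.1.20]{Di04}. Hence the maps
\[
IC_X\longrightarrow Rj_*\Q_{X^\circ}\longleftarrow R\pi_*\Q_{\tilde X}
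\]
are isomorphisms on cohomology sheaves in degrees $\le c-2$. They
underlie maps of complexes of mixed Hodge modules \cite{Sa90}. Now take
stalks at $p$ and use proper base change.
\end{proof}

\begin{rem}
{\upshape For an explicit example, take $K=L=2$, all summands equal to
$\C^2$, all subspaces of dimension one, and
\[
x=\begin{pmatrix}1&1\\1&\operatorname{diag}(1,2)\end{pmatrix}.
\]
Then $P_x$ consists of two points. Here $\delta=4$ and $e=2$, so $c=2$
gives $m=8$ and $r=24$. Thus the Springer fiber of type $(3^{24})$ has
a component which is neither normal nor Cohen--Macaulay. We have not
tried to make this example, or the rank $17$, minimal.}
\end{rem}

\begin{rem}
{\upshape The properties in Corollary~\ref{cor:local} are invariant
under smooth equivalence. By Lemma~\ref{lem:transfer}, they all occur
on orbital varieties and on Mirkovi\'c--Vilonen cycles of type $A$.
Moreover, when $\v$ is supported on a full subdiagram,
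$\mathcal{L}(\v,\w)$ is the quiver variety of that subdiagram. So
Theorem~\ref{thm:local} holds in every symmetric Kac--Moody type
containing $A_{17}$ as a full subdiagram. This includes each of the
four families $A_n$, $D_n$, $A_n^{(1)}$ and $D_n^{(1)}$ of
\cite{Sav06} for large $n$.}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Intersections of components}
\label{sec:inter}

For an $h$-element subset $J\subset\{1,\dots,L\}$, let $\Delta_J$ be
the determinant of the vectors indexed by $J$. We regard it as an
equation on $(\P^{h-1})^L$, or on the space of $h\times L$ matrices.
The following lemma is the classical construction of von Staudt, as
used in \cite{Mn88,BB03}.

\begin{lem}
\label{lem:staudt}
Let $Y$ be an affine scheme of finite type over $\Q$. There is an
integer $L$, and there are sets $\J_0$ and $\J_1$ of triples, such that
the subscheme
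\begin{equation}
\label{eq:stratum}
\{\Delta_J=0\text{ for }J\in\J_0,\quad
\Delta_J\ne0\text{ for }J\in\J_1\}\subset(\P^2)^L
\end{equation}
is isomorphic to $PGL_3\times Y_\C$.
\end{lem}

\begin{proof}
Require the first four points to be in general position. This splits
off a factor $PGL_3$, and lets us take these points to be $(0,0)$,
$(1,1)$, and the horizontal and vertical points at infinity. For each
affine coordinate of $Y$, add a point which lies on the horizontal axis
and not on the line at infinity. Such a point has the form $(a,0)$ and
contributes a factor $\mathbb{A}^1$.

Every further point will be the intersection of two lines, each spanned
by two earlier points. In each case the spanning points are distinct,
and the two lines are distinct, for all values of the coordinates. So
the new point is determined by two equations $\Delta_J=0$, and adding
it does not change the scheme. In this way we first obtain $(1,0)$.
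Given $(a,0)$ and $(b,0)$, we obtain in turn
\begin{itemize}
\item $(a,1)$ and $(b,b)$, using vertical lines;
\item the point at infinity $p_a$ of the line through $(0,0)$ and
$(a,1)$;
\item $(a+b,1)$, on the line through $(b,0)$ and $p_a$;
\item $(ab,b)$, on the line through $(0,0)$ and $p_a$ and on the
horizontal line through $(b,b)$;
\item $(a+b,0)$ and $(ab,0)$, using vertical lines.
\end{itemize}
Write the equations of $Y$ as $f=g$, where $f$ and $g$ have
non-negative integer coefficients. Construct $(f,0)$ and $(g,0)$, and
require them to be collinear with the vertical point at infinity. This
imposes exactly the equation $f=g$.
\end{proof}

\begin{theo}
\label{thm:inter}
Let $Y$ be a scheme of finite type over $\Q$ and let $y\in Y(\C)$. Then
$(Y_\C,y)$ is smoothly equivalent to a point of a scheme-theoretic
intersection of irreducible components of a Springer fiber of type
$(3^r)$. The same holds for a quiver variety of type $A$.
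\end{theo}

\begin{proof}
We may assume that $Y$ is affine. Take $L$, $\J_0$ and $\J_1$ from
Lemma~\ref{lem:staudt}. Apply Proposition~\ref{prop:three} with $K=1$,
$A=\C^3$ and $B_1=\dots=B_L=\C$, so that $R$ is the space of
$3\times L$ matrices. For $J\in\J_0$, prescribe $\dim A'=2$, and
$\dim B_l'=1$ or $0$ according as $l\in J$ or $l\notin J$. Then $\D$ is
the reduced hypersurface $\Delta_J=0$. Let $D_J$ be the corresponding
Schubert locus. By Theorem~\ref{thm:comp}(3), there is an equality of
schemes
\[
X_\F\cap\bigcap_{J\in\J_0}X_{D_J}=\bigcap_{J\in\J_0}D_J\subset\F .
\]
This scheme has the open subscheme
$O\times\{x\in R\mid\Delta_J=0\text{ for }J\in\J_0\}$. The part of it
where all columns of $x$ are non-zero and $\Delta_J\ne0$ for $J\in\J_1$
is smooth and surjective over \eqref{eq:stratum}, and hence over
$Y_\C$. By Proposition~\ref{prop:maffei}, this proves the statement for
quiver varieties. The components $\hat X_D$ are the preimages of the
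$X_D$ under the smooth morphism from complete to partial flags, and the
statement for Springer fibers follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cohomology of components}
\label{sec:cohom}

We now use the global part of Theorem~\ref{thm:comp}. Composition
factors are taken in the category of rational mixed Hodge structures.
We begin with a standard consequence of localization.

\begin{lem}
\label{lem:loc}
Let a torus $T$ act linearly on a projective variety $X$. Then every
composition factor of $H^i(X^T)$ is a Tate twist of a composition
factor of $H^{i'}(X)$ for some $i'\equiv i \pmod 2$.
\end{lem}

\begin{proof}
Replacing $T$ by a generic one-parameter subgroup, we may assume that
$T=\C^*$. The Gysin sequence
\[
H_T^{k-2}(X)(-1)\to H_T^k(X)\to H^k(X)
\]
is an exact sequence of mixed Hodge structures. By induction, each
composition factor of $H_T^k(X)$ is a Tate twist of a composition
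factor of some $H^{k-2j}(X)$. For large $k$, the localization theorem
gives $H_T^k(X)\cong H_T^k(X^T)=\bigoplus_jH^{k-2j}(X^T)(-j)$.
\end{proof}

Let $h\ge2$ and let $\J$ be a non-empty set of $h$-element subsets of
$\{1,\dots,L\}$. Put
\[
\Sigma_\J=\bigcup_{J\in\J}\{\Delta_J=0\}\subset(\P^{h-1})^L .
\]

\begin{prop}
\label{prop:union}
Let $n=L+2$ and $r=h+|\J|$. There is a Schubert locus $D$ and a torus
acting on $X_D$ such that $\Sigma_\J$ is an open and closed subset of
the fixed set.
\end{prop}

\begin{proof}
Let $C=C_+\oplus C_-$, where $C_+=\C^h$ and $C_-$ has a basis
$(e_J)_{J\in\J}$. Let $T=(\C^*)^\J$ act by scaling the vectors $e_J$,
and trivially on $C_+$. For lines $v_1,\dots,v_L\subset C_+$, consider
the $n$ subspaces
\[
F_l=v_l\oplus\langle e_J\mid l\notin J\rangle\quad(1\le l\le L),
\qquad F_+=C_+,\qquad F_-=C_- .
\]
Let $\F$ be the product of the $n$ Grassmannians containing them. As
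the $v_l$ vary, these points sweep out a connected component of $\F^T$,
which is isomorphic to $(\P^{h-1})^L$. Let $D\subset\F$ be the Schubert
locus defined by
\[
\dim V=h,\qquad \dim(V\cap F_l)\ge1,\qquad
\dim(V\cap F_+)\ge h-1,\qquad \dim(V\cap F_-)\ge1 .
\]

At a point of $(\P^{h-1})^L$, the solutions $V$ form a $T$-stable
projective variety. If it is non-empty, it contains a $T$-fixed point.
A $T$-stable $V$ is the sum of a subspace of $C_+$ and the span of some
of the $e_J$. The conditions at $F_+$ and $F_-$ then say that
$V=V_+\oplus\C e_J$ for a hyperplane $V_+\subset C_+$ and a single
$J\in\J$. The condition at $F_l$ is automatic if $l\notin J$, and says
that $v_l\subset V_+$ if $l\in J$. So a solution exists if and only if
$\Delta_J=0$ for some $J\in\J$. That is,
$D\cap(\P^{h-1})^L=\Sigma_\J$.

Thus $\Sigma_\J$ is open and closed in $D^T$. By
Theorem~\ref{thm:comp}(4), it is open and closed in the fixed set of
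$\C^*\times T$ on $X_D$.
\end{proof}

\begin{theo}
\label{thm:global}
\begin{enumerate}
\item Let $Y$ be a variety over $\Q$. Every composition factor of
$H_c^*(Y_\C)$ is a Tate twist of a composition factor of $H^*(X)$, for
some irreducible component $X$ of a Springer fiber of type $A$.
\item The Springer fiber of type $(6^6)$ has an irreducible component
with non-zero cohomology in some odd degree.
\end{enumerate}
In particular, there are components which have no paving by affine
spaces. Both statements also hold for suitable quiver varieties of
type $A$ in place of Springer fibers.
\end{theo}

\begin{proof}
Since $\hat X_D\to X_D$ is a flag bundle, $H^*(X_D)$ embeds in
$H^*(\hat X_D)$. By Proposition~\ref{prop:maffei}, it is therefore
enough to find components of the form $X_D$ with the required
properties.

(1) Call a complex variety \emph{good} if each composition factor of
its compactly supported cohomology is a Tate twist of a composition
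factor of some $H^*(X_D)$. If two out of a variety, a closed subset and
its complement are good, then so is the third, by the long exact
sequence. The variety $(\P^2)^L$ is good, as its cohomology is of Tate
type. Each $\Sigma_\J\subset(\P^2)^L$ is good by
Proposition~\ref{prop:union} and Lemma~\ref{lem:loc}.

We claim that the reduced variety underlying \eqref{eq:stratum} is good
for all $\J_0$ and $\J_1$. If $\J_0$ is empty, it is the complement of
$\Sigma_{\J_1}$, or all of $(\P^2)^L$. Otherwise choose $J\in\J_0$ and
put $\J_0'=\J_0\setminus\{J\}$. The variety attached to $(\J_0,\J_1)$
is the complement of the one attached to $(\J_0',\J_1\cup\{J\})$ in the
one attached to $(\J_0',\J_1)$. So the claim follows by induction on
$|\J_0|$.

By Lemma~\ref{lem:staudt}, $PGL_3\times Y_\C$ is good for every affine
$Y$ over $\Q$. By the K\"unneth formula its compactly supported
cohomology contains a Tate twist of $H_c^*(Y_\C)$, so $Y_\C$ is good.
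An arbitrary $Y$ has a finite stratification by affine varieties, and
is therefore good as well.

(2) Take $h=2$, $L=4$ and $\J=\{\{1,2\},\{2,3\},\{3,4\},\{4,1\}\}$.
Then $n=r=6$ in Proposition~\ref{prop:union}. By Lemma~\ref{lem:loc},
it suffices to show that $\Sigma=\Sigma_\J\subset(\P^1)^4$ has
cohomology in an odd degree. The complement of $\Sigma$ is the variety
of proper colorings of a $4$-cycle by points of $\P^1$. Its class in
the Grothendieck ring of varieties is the value $q^4+q$ of the
chromatic polynomial at $q+1$, where $q=[\mathbb{A}^1]$. Hence
\[
[\Sigma]=(q+1)^4-(q^4+q)=4q^3+6q^2+3q+1,
\]
and so $\sum_i(-1)^i\dim\operatorname{gr}^W_2H^i(\Sigma)=3$. On the
other hand, $\Sigma$ is an ample divisor. By the Lefschetz hyperplane
theorem, $H^2(\Sigma)\cong H^2((\P^1)^4)$, which is pure of weight $2$
and has dimension $4$. Therefore
$\operatorname{gr}^W_2H^i(\Sigma)\ne0$ for some odd $i$.

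Finally, a projective variety with an affine paving has cohomology only
in even degrees.
\end{proof}

\begin{rem}
{\upshape There are only countably many components, so
Theorem~\ref{thm:global}(1) cannot hold for all complex varieties. It
does cover all varieties over number fields, since these may be
regarded as schemes over $\Q$. In contrast with
Theorems~\ref{thm:local} and \ref{thm:inter}, its proof uses Jordan
blocks of unbounded size, and we do not know whether size three
suffices. All three theorems use an unbounded number of blocks. They
say nothing about Springer fibers with a fixed number of Jordan
blocks.}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
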